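\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Subconvexity in both spectral aspects]{Subconvexity for Rankin--Selberg $L$-functions\\ in both spectral aspects}
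\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the second moment of $L(\frac12+it,f\times g)$ as $g$ runs over a short spectral window, uniformly in the weight or spectral parameter of $f$. The forms may be holomorphic or Maass, of any fixed level and any nebentypus. The estimate is explicit throughout the range in which the conductor drops. It gives subconvexity as soon as the two parameters differ by a small power of their size, and it gives the Weyl bound when the conductor does not drop. The main point of the proof is that a dispersive estimate for $g$ compensates for the possible concentration of $f$ in phase space.
\end{abstract}

\maketitle

\section{Introduction}
Let $f$ and $g$ be primitive cusp forms, holomorphic or Maass, whose levels divide $N$. Write $\chi_f$ for the nebentypus of $f$ and $\lambda_f(m)$ for its normalized Hecke eigenvalues. We measure the size of $f$ by its Laplace eigenvalue
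\[
c_f=\begin{cases}
\frac14+t_f^2&\text{if $f$ is a Maass form with spectral parameter $t_f$},\\
\frac k2\bigl(1-\frac k2\bigr)&\text{if $f$ is holomorphic of weight $k$}.
\end{cases}
\]
Apart from the Euler factors at primes dividing $N$, the Rankin--Selberg $L$-function is
\[
L(s,f\times g)=L(2s,\chi_f\chi_g)\sum_{m=1}^\infty\frac{\lambda_f(m)\lambda_g(m)}{m^s}
\quad\text{for }\Re(s)>1.
\]

Fix $N$ and $t\in\R$. Order the forms so that $|c_g|\le|c_f|$, assume that $|c_f|\ge1$, and put
\[
T=|c_f|^{\frac12}\quad\text{and}\quad D=1+\frac{|c_f-c_g|}{T},
\]
so that $1\le D\le 3T$. For holomorphic forms of weights $k\ge l$, for example, $T\asymp k$ and $D\asymp1+k-l$. The analytic conductor has size $(TD)^2$, and the convexity estimate reads
\[
|L(\tfrac12+it,f\times g)|\ll(TD)^{\frac12+\varepsilon}.
\]
A Weyl-type estimate would replace $\frac12$ by $\frac13$, and the Lindel\"of hypothesis would replace it by $0$. One says that the conductor drops when $D$ is much smaller than $T$.

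In degree $2$, the Weyl exponent in the $t$ aspect is due to Good \cite{Good} for level $1$ and to Booker, Milinovich, and Ng \cite{BMN} for any level. Holowinsky, Munshi, Sharma, and Streipel \cite{HMSS} have gone beyond it for level $1$. For $L(s,f\times g)$ with $g$ fixed, subconvexity in the weight of $f$ was proved by Sarnak \cite{Sarnak}. The Weyl bound $T^{\frac23+\varepsilon}$ was then reached by Jutila and Motohashi \cite{JM} and by Lau, Liu, and Ye \cite{LLY}. Blomer, Jana, and Nelson \cite{BJN} extended it to triple products with two fixed factors, which includes the $t$ aspect for fixed $f$ and $g$.

Here we let both forms vary, with no condition on their relative position.

\begin{theorem}\label{mainthm}
Let $f$ be a primitive cusp form of level dividing $N$, with $T=|c_f|^{\frac12}\ge1$. Let $c\in[-T^2,T^2]$ and $D=1+|c_f-c|/T$. Let $\cF$ be the set of primitive cusp forms $g$ of level dividing $N$ such that $|c_g-c|\le T$. Then
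\[
\sum_{g\in\cF}|L(\tfrac12+it,f\times g)|^2\ll_{N,t,\varepsilon}
T^{1+\varepsilon}\min\bigl\{D^{\frac12},(TD)^{\frac16}\bigr\}.
\]
\end{theorem}

The set $\cF$ has $O(T)$ elements, and for $|c|\asymp T^2$ it is a window of bounded length in the weight or spectral parameter. Taking $c=c_g$ and keeping one term gives the following.

\begin{corollary}\label{maincor}
With $f$, $g$, $T$, and $D$ as at the start of the introduction,
\[
|L(\tfrac12+it,f\times g)|\ll_{N,t,\varepsilon}
T^{\frac12+\varepsilon}\min\bigl\{D^{\frac14},(TD)^{\frac1{12}}\bigr\}
\ll T^{\frac23+\varepsilon}.
\]
This is a subconvexity estimate whenever $D$ exceeds a fixed positive power of $T$, and it is the Weyl bound when $D\asymp T$.
\end{corollary}

\begin{remark}
We do not reach the Weyl exponent when $D$ is smaller than $T$ by a power. For $D\ge\sqrt T$ the bound exceeds $(TD)^{\frac13+\varepsilon}$ by the factor $(T/D)^{\frac14}$. For bounded $D$, the case related to quantum unique ergodicity, we only recover convexity. We make no claim of uniformity in $t$ or $N$.
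\end{remark}

Some subconvexity estimates with two varying forms were already available. When $D\asymp T$, a small power saving follows from Nelson's theorem on standard $L$-functions \cite{Nelson} together with Ramakrishnan's transfer to $\GL_4$ \cite{Ram}. Hu, Michel, and Nelson \cite{HMN} extend the amplification method of Michel and Venkatesh \cite{MV} to settings with joint ramification and conductor dropping. Our proof uses no amplifier.

The argument runs as follows. A dyadic piece of the $L$-function is written as a period $\int\varphi_f\overline{\varphi_g}\,\Phi$ over $\Gamma_1(N)\backslash\SL_2(\R)$, where $\Phi$ is an oscillating sum over primitive lattice vectors. The test vectors are localized in the sense of Nelson and Venkatesh \cite{NV}, at scales modelled on \cite{BJN}, which is the closest earlier work. When $g$ is fixed, one can remove $\varphi_f$ by Cauchy's inequality and bound the two remaining factors separately. For a varying form the required $L^4$ bound is not known, since the form might concentrate near a curve in phase space.

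Instead, we cut the quotient into two-dimensional pieces on which $\varphi_g$ approximately solves a Schr\"odinger equation. A bilinear identity of Ozawa and Tsutsumi \cite{OT} then controls half a derivative of $|\varphi_g|^2$ using only the $L^2$ norm of $\varphi_g$. The dual estimate for $|\Phi|^2$ (Proposition~\ref{pairs}) comes from the spacing of Farey fractions, which also underlies Jutila's method in \cite{BMN}, and from Fefferman's count of quadruples on a convex curve \cite{Fefferman}. Of $\varphi_f$ we need only the mean square on each piece (Proposition~\ref{mass}). We bound it by adapting C\'ordoba's argument for the Kakeya maximal function \cite{Cordoba}, using Sobolev norms of automorphic functionals in the spirit of Bernstein and Reznikov \cite{BR}.

Section~\ref{s:forms} collects standard facts about automorphic forms. Section~\ref{s:proof} proves Theorem~\ref{mainthm} assuming the two propositions, which are established in Sections~\ref{s:pairs} and \ref{s:mass}.

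\section{Automorphic forms}\label{s:forms}
Only finitely many forms are involved when $T$ is bounded, so we take $T$ large. Replacing $N$ by $4N$, we assume $N\ge4$. Implied constants may depend on $N$, $t$, and $\varepsilon$. We write $U\lesssim V$ for $U\ll T^\varepsilon V$, where $\varepsilon>0$ is arbitrarily small and may change from line to line.

Let $G=\SL_2(\R)$, $\Gamma=\Gamma_1(N)$, and $\cX=\Gamma\backslash G$. Put
\[
n(r)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},
\]
and give the Lie algebra $\fg$ the basis
\[
\be=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\bh=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\qquad
\bff=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
For $X\in\fg$ and a unitary representation $\pi$, let $\widehat X=-i\,\mathrm{d}\pi(X)$. This is a symmetric operator on smooth vectors. We abbreviate $\widehat\be,\widehat\bh,\widehat\bff$ to $E,H,F$.

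We recall the Kirillov model (see \cite{JL} and \cite[\S3.2]{MV}). Let $f$ be primitive of level dividing $N$. The smooth vectors in the archimedean component of its automorphic representation form a space of functions $W$ on $\R^\times$ that contains $C_c^\infty(\R^\times)$. The action $\pi_f$ of $G$ is unitary for the norm of $L^2(\R^\times,\mathrm{d}z/|z|)$, and
\begin{equation}\label{kirillov}
E=z,\qquad H=-iz\frac{\mathrm{d}}{\mathrm{d}z},\qquad F=\frac{c_f}{z}-Hz^{-1}H.
\end{equation}
The last formula expresses the fact that $\bh^2-\bh+\be\bff$ acts by $-c_f$. Taking the new vector at each finite place, we obtain a $G$-equivariant map $W\mapsto\varphi_{f,W}$ into the rapidly decreasing smooth functions on $\cX$, with
\begin{equation}\label{fourier}
\varphi_{f,W}(n(r)a(y))=\sum_{m\ne0}\frac{\lambda_f(|m|)}{|m|^{\frac12}}W(2\pi my)\,e^{2\pi imr}.
\end{equation}
The images of these maps for distinct $f$ are orthogonal in $L^2(\cX)$.

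\begin{lemma}\label{averages}
Let $f$ be any primitive cusp form of level dividing $N$ with $|c_f|\le2T^2$.
\begin{itemize}
\item[(i)] We have $\|\varphi_{f,W}\|_2\lesssim\|W\|$.
\item[(ii)] For each $\sigma\in\SL_2(\Z)$ there are numbers $\rho_\sigma(m)$, independent of $W$, such that
\[
\varphi_{f,W}(\sigma n(r)a(y))=\sum_{m\ne0}\frac{\rho_\sigma(m)}{|m|^{\frac12}}W\Bigl(\frac{2\pi my}N\Bigr)e^{2\pi imr/N},
\]
and, for $x\ge1$,
\[
\sum_{m\le x}|\lambda_f(m)|^4+\sum_{0<|m|\le x}|\rho_\sigma(m)|^4\ll x(xT)^\varepsilon.
\]
\end{itemize}
Moreover, the set $\cF$ of Theorem~\ref{mainthm} has $O(T)$ elements.
\end{lemma}
\begin{proof}
The Rankin--Selberg method gives $\|\varphi_{f,W}\|_2^2\asymp L(1,\Ad f)\|W\|^2$ (see \cite[\S2.2]{MV}), and $L(1,\Ad f)\lesssim1$ by \cite{Li}. This proves (i).

The formula in (ii) is the adelic Whittaker expansion, with the finite component translated by an element of $\SL_2(\widehat\Z)$. At $p\mid N$, the translated new vector has bounded norm and bounded level. Its Kirillov function is therefore $O(|z|_p^{1/2-7/64-\varepsilon})$, by \cite[\S3.2]{MV} and \cite{BB}. Hence, if $|m|=m_1m_2$ with $m_1\mid N^\infty$ and $(m_2,N)=1$, then
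\[
|\lambda_f(|m|)|+|\rho_\sigma(m)|\ll m_1^{\frac18}|\lambda_f(m_2)|.
\]
The series $\sum_{(m,N)=1}|\lambda_f(m)|^4m^{-1-\varepsilon}$ is bounded by a constant times the partial $L$-function of $\Pi\times\widetilde\Pi$ at $1+\varepsilon$, where $\Pi=1\boxplus\Ad f$. This is $\lesssim1$ by \cite{GJ} and \cite{Li}. Since $\sum_{m_1\mid N^\infty}m_1^{-1/2}$ converges, (ii) follows.

The last assertion follows from the local Weyl law and the dimension formula for holomorphic forms.
\end{proof}

For $w\in C_c^\infty([\frac12,2])$ and $M\ge1$, define
\[
B_g(w)=B_g(w;M)=\sum_{m=1}^\infty\frac{\lambda_f(m)\overline{\lambda_g(m)}}{m}\,w\Bigl(\frac mM\Bigr).
\]

\begin{lemma}\label{afe}
In the setting of Theorem~\ref{mainthm}, there is a bounded family $(w_v)_{v\in\R}$ in $C_c^\infty([\frac12,2])$, independent of $f$ and $g$, such that for $g\in\cF$,
\[
|L(\tfrac12+it,f\times\bar g)|\lesssim T^{-10}+\sum_{M}\sqrt M\int_\R|B_g(w_v;M)|\,e^{-|v|}\,\mathrm{d}v.
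\]
Here $M$ runs over the powers of $2$ in $[1,(TD)^{1+\varepsilon}]$.
\end{lemma}
\begin{proof}
The analytic conductor is $O((TD)^2)$. We apply the approximate functional equation \cite[Theorem~5.3 and Proposition~5.4]{IK}, taking as test function a Gaussian times a polynomial that cancels any poles. The quotient of $L(s,f\times\bar g)$ by $\sum\lambda_f(m)\overline{\lambda_g(m)}m^{-s}$ is a Dirichlet series that converges absolutely, with a uniform bound, for $\Re(s)\ge\frac12+\varepsilon$.

Insert a dyadic partition of unity $\sum_Mw_0(m/M)$ in the variable $m$. The terms with $M>(TD)^{1+\varepsilon}$ are negligible. In the others we write the cutoff as a Mellin integral on $\Re(s)=\frac12+\varepsilon$, where its transform has Gaussian decay. The dual sum is treated in the same way after conjugation. This gives the lemma with $w_v(x)=e^{-|v|}w_0(x)x^{\frac12-\varepsilon-iv}$.
\end{proof}

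\section{Proof of Theorem~\ref{mainthm}}\label{s:proof}
\subsection{Initial reduction}
Define
\[
\kappa=\frac c{T^2},\qquad d=\frac{c_f-c}T,\qquad
\ell=\max\bigl\{T^{\frac12},(TD)^{\frac13}\bigr\},\qquad J=\frac{\ell^2}T.
\]
Then $|\kappa|\le1$, $D=1+|d|$, and
\begin{equation}\label{params}
J\ge1,\qquad \ell^3\ll T^2,\qquad D\le J\ell,\quad\text{with $D=J\ell$ if $D\ge\sqrt T$}.
\end{equation}
The bound in Theorem~\ref{mainthm} equals $T^\varepsilon\ell^2\min\{D,T/D\}^{\frac12}$. The set $\cF$ is stable under $g\mapsto\bar g$. So, by Lemma~\ref{afe}, it is enough to prove that
\begin{equation}\label{goal1}
M\sum_{g\in\cF}|B_g(w;M)|^2\lesssim\ell^2\min\{D,T/D\}^{\frac12}
\end{equation}
for $1\le M\le(TD)^{1+\varepsilon}$, uniformly for $w$ in a bounded subset of $C_c^\infty([\frac12,2])$. We fix such $M$ and $w$, and put
\[
Q^2=\frac{2\pi M}T\lesssim D\qquad\text{and}\qquad A=\frac{Q^2}J.
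\]
From now on $\delta>0$ is a sufficiently small absolute constant, and $\psi\in C_c^\infty((-\delta,\delta))$ is a fixed nonnegative function of integral $1$.

\subsection{Test vectors and unfolding}
Fix $W_0\in C_c^\infty([-1,1])$ with $\|W_0\|_2=1$. Let
\[
W(z)=\sqrt\ell\,W_0\bigl(\ell\log(z/T)\bigr)\quad\text{for }z>0,
\]
and $W(z)=0$ for $z<0$. This is a unit vector in every Kirillov model, and $\|(E-T)W\|\ll T/\ell$ and $\|H^jW\|\ll_j\ell^j$. We write $\varphi_f=\varphi_{f,W}$ and $\varphi_g=\varphi_{g,W}$.

Let $Y=\bff+\kappa\be$. Then
\[
\exp(uY)=\begin{pmatrix}C(u)&\kappa S(u)\\S(u)&C(u)\end{pmatrix},\qquad
C(u)=\cosh(\sqrt\kappa\,u),\quad S(u)=\frac{\sinh(\sqrt\kappa\,u)}{\sqrt\kappa},
\]
with $S(u)=u$ if $\kappa=0$. Note that $C^2-\kappa S^2=1$. By \eqref{kirillov}, in the model of $g$ we have
\begin{equation}\label{Yformula}
\widehat Y=2\kappa T+\kappa\frac{(z-T)^2}z+\frac{c_g-c}z-Hz^{-1}H,
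\end{equation}
and likewise for $f$. Thus $\|(\widehat Y-2\kappa T)W\|\ll J$ in the model of $g\in\cF$. In the model of $f$ we have $\|(\widehat Y-2\kappa T-d)W\|\ll J+D/\ell\ll J$. Writing $W_f^u=\pi_f(\exp uY)W$, and similarly for $g$, we deduce that
\begin{equation}\label{overlap}
e^{-idu}\int_{\R^\times}W_f^u(z)\overline{W_g^u(z)}\,\frac{\mathrm{d}z}{|z|}=1+O(\delta)
\quad\text{for }|u|\le\delta/J,
\end{equation}
with an absolute implied constant. Next, $\Ad(\exp(-uY))\be=C^2\be+2SC\bh-S^2\bff$. So in either model, and for the same $u$,
\begin{equation}\label{stay}
\begin{split}
\|(E-T)W^u\|&=\bigl\|\bigl(C^2(E-T)+2SC\,H-S^2(F-\kappa T)\bigr)W\bigr\|\\
&\ll\frac T\ell+\frac\ell J+\frac{D+J+T/\ell}{J^2}\ll\frac T\ell.
\end{split}
\end{equation}

On a narrow sector of row vectors around $(0,1)$ we use the coordinates $(y,u)$ defined by $v=y^{-\frac12}(S(u),C(u))$. This vector is the bottom row of $n(r)a(y)\exp(uY)$, and we normalize Haar measure to be $y^{-2}\,\mathrm{d}r\,\mathrm{d}y\,\mathrm{d}u$. Define
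\[
\Phi(x)=\sum_v\alpha(vx)e^{-id\,u(vx)},\qquad
\alpha=Q^2y\,w\Bigl(\frac1{Q^2y}\Bigr)\psi(Ju).
\]
Here and below, $v$ runs over the bottom rows of the elements of $\Gamma$, and amplitudes are extended by zero outside the sector. Two distinct vectors $vx,v'x$ in the sector have determinant $(yy')^{-\frac12}S(u-u')$, and this is a nonzero integer. Hence
\begin{equation}\label{spacing}
|u-u'|\gg Q^{-2}\quad\text{if }y\asymp y'\asymp Q^{-2},
\end{equation}
uniformly in $x$. In particular, $\Phi(x)$ has $O(1+A)$ nonzero terms.

Put $P_g(w)=\int_\cX\varphi_f\overline{\varphi_g}\,\Phi$. Unfolding and using \eqref{fourier}, we get
\begin{equation}\label{unfold}
P_g(w)=Q^2\int_\R\psi(Ju)e^{-idu}\int_{\R^\times}W_f^u(z)\overline{W_g^u(z)}\,\mathcal B(z)\,\frac{\mathrm{d}z}{|z|}\,\mathrm{d}u,
\end{equation}
where $\mathcal B(z)=B_g(w;M|z|/T)$. Let $w_1(x)=xw'(x)$. Taylor's theorem and Lemma~\ref{averages}(ii) give
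\[
\mathcal B(z)=B_g(w)-\frac{z-T}TB_g(w_1)+O\Bigl(T^\varepsilon\frac{(z-T)^2}{T^2}\Bigr)
\]
for $|z-T|\le T/2$. For the other $z$ this follows by estimating each term trivially. By \eqref{overlap} and \eqref{stay},
\[
A^{-1}P_g(w)=(1+O(\delta))B_g(w)+O\bigl(\ell^{-1}|B_g(w_1)|+T^\varepsilon\ell^{-2}\bigr).
\]
The same formula for $w_1$, with its error term estimated trivially, shows that $B_g(w_1)\ll A^{-1}|P_g(w_1)|+T^\varepsilon\ell^{-1}$. Therefore
\[
B_g(w)\ll A^{-1}\bigl(|P_g(w)|+|P_g(w_1)|\bigr)+T^\varepsilon\ell^{-2}.
\]
The last term contributes $\lesssim MT\ell^{-4}\lesssim T/\ell$ to \eqref{goal1}, which is acceptable. Also $M/A\asymp\ell^2$. By duality, it now suffices to show that
\begin{equation}\label{goal2}
|P|^2\lesssim A\min\{D,T/D\}^{\frac12},\qquad\text{where }P=\int_\cX\varphi_f\overline\varphi\,\Phi,
\end{equation}
for every $\varphi=\sum_{g\in\cF}b_g\varphi_g$ with $\sum|b_g|^2=1$. By orthogonality and Lemma~\ref{averages}(i), $\|\varphi\|_2\lesssim1$.

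If $A\le1$ then $|\Phi(x)|^2\ll\sum_v|\alpha(vx)|$. Unfolding as in \eqref{unfold} then gives $\|\varphi_f\Phi\|_2^2\lesssim A$, and \eqref{goal2} follows by Cauchy's inequality. So we assume from here on that $A\ge1$.

\subsection{Pairs of lattice vectors and the mass of $\varphi_f$}
Let $\partial_X$ denote differentiation along right multiplication by $\exp(sX)$. In our coordinates,
\begin{equation}\label{fields}
\partial_\bh u=SC,\qquad\partial_\bh\log y=C^2+\kappa S^2,\qquad
\partial_\be u=-S^2,\qquad\partial_\be\log y=-2SC.
\end{equation}
Multiplication by $\exp(u_0Y)$ fixes $y$ and adds $u_0$ to $u$.

For $0<\theta\le4\delta/J$, a \emph{pair sum of width $\theta$} is a function on $\cX$ of the form
\[
\Psi(x)=\sum_{v,v'}\beta(vx,v'x)\,e^{-id(u(vx)-u(v'x))},
\]
where $\beta$ satisfies two conditions. It is supported where
\[
Q^2y,\ Q^2y'\in[\tfrac12,2],\qquad|u|\le\delta/J,\qquad\theta/2\le|u-u'|\le2\theta,
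\]
and each of its derivatives in the variables $Q^2y$, $Q^2y'$, $Ju$, and $(u-u')/\theta$ is $O(1)$. By \eqref{spacing} and a dyadic partition of unity,
\begin{equation}\label{decomp}
|\Phi|^2=O(A)+\sum_\theta\Psi_\theta.
\end{equation}
The first term comes from $v=v'$, the sum has $O(\log T)$ terms, and $\Psi_\theta$ is a pair sum of width $\theta$.

By \eqref{fields}, $\partial_\bh$ preserves the conditions on $\beta$, and $|\partial_\bh(u-u')|\asymp\theta$. So if $\Psi$ has width $\theta$ and $D\ge2$, there are pair sums $\Psi',\Psi'',\Psi'''$ of width $\theta$ with
\begin{equation}\label{derivs}
\partial_\bh\Psi=(1+D\theta)\Psi'\qquad\text{and}\qquad
\Psi=(D\theta)^{-1}\bigl(\partial_\bh\Psi''+\Psi'''\bigr).
\end{equation}
To construct $\Psi''$, multiply $\beta$ by $iD\theta/(d\,\partial_\bh(u-u'))$. The next estimate is proved in Section~\ref{s:pairs}.

\begin{proposition}\label{pairs}
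Every pair sum $\Psi$ of width $\theta$ satisfies
\[
\|\Psi\|_2^2\lesssim A^2\Bigl(J\theta+\frac1{1+D\theta}\Bigr).
\]
\end{proposition}

We shall use two local averages of a function $\Theta$ on $\cX$. Put $s_0=\ell/T$ and $x_{\tau,s}=x\exp(\tau Y)a(e^s)$, and define
\[
\langle\Theta\rangle(x)=\frac1{s_0}\int_{-\delta}^\delta\int_{-2s_0}^{2s_0}\Theta(x_{\tau,s})\,\mathrm{d}s\,\mathrm{d}\tau.
\]
For $0<\varrho\ll1$, let $[\Theta]_\varrho(x)$ be the mean value of $\Theta(xn(r)a(e^s))$ over $|r|,|s|\le\varrho$. The following is proved in Section~\ref{s:mass}.

\begin{proposition}\label{mass}
If $D\le\sqrt T$ then $\bigl\|[\,|\varphi_f|^2]_{1/D}\bigr\|_2^2\lesssim D$. If $D\ge\sqrt T$ then $\bigl\|\langle|\varphi_f|^2\rangle\bigr\|_2^2\lesssim T/D$.
\end{proposition}

These two results already settle the case $D\le\sqrt T$, in which $J=1$. By \eqref{decomp} and Proposition~\ref{pairs}, $\|\Phi\|_4^2\lesssim A$. The same holds for $D^{-1}\partial_\bh\Phi$ and $D^{-1}\partial_\be\Phi$, which by \eqref{fields} are sums of the same shape. Let $\Phi^*(x)$ be the supremum of $|\Phi(xn(r)a(e^s))|$ over $|r|,|s|\le1/D$. Sobolev's inequality on this square gives $\|\Phi^*\|_4^2\lesssim A$. By invariance of the measure and H\"older's inequality,
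\[
|P|\le\int_\cX[\,|\varphi_f|^2]_{1/D}^{\frac12}\,[\,|\varphi|^2]_{1/D}^{\frac12}\,\Phi^*
\le\bigl\|[\,|\varphi_f|^2]_{1/D}\bigr\|_2^{\frac12}\,\|\varphi\|_2\,\|\Phi^*\|_4
\lesssim D^{\frac14}A^{\frac12}.
\]
This is \eqref{goal2}.

\subsection{A dispersive estimate and conclusion of the proof}
It remains to treat $D\ge\sqrt T$, so that $D=J\ell$. On functions of $(\tau,s)$, define
\[
\cH=\kappa Ts^2+T^{-1}\partial_s^2\qquad\text{and}\qquad\cL=-i\partial_\tau-\cH.
\]
The next lemma is a form of the identity in \cite{OT}, with a quadratic potential.

\begin{lemma}\label{dispersive}
Let $U\in C_c^\infty((-\delta,\delta)\times\R)$ and $q=|U|^2$, and put $\hat q(\tau,\eta)=\int q(\tau,s)e^{i\eta s}\,\mathrm{d}s$. Then
\[
\sup_\tau\int q(\tau,s)\,\mathrm{d}s\ll\|\cL U\|_2^2
\qquad\text{and}\qquad
\iint|\eta|\,|\hat q(\tau,\eta)|^2\,\mathrm{d}\eta\,\mathrm{d}\tau\ll T\|\cL U\|_2^4.
\]
\end{lemma}
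\begin{proof}
Duhamel's formula gives $U(\tau)=i\int_{-\delta}^\tau e^{i(\tau-\tau')\cH}(\cL U)(\tau')\,\mathrm{d}\tau'$, and this proves the first bound.

For the second, put $p=-i\partial_s$. The Heisenberg equations are linear, and their solution is
\[
e^{-i\tau\cH}\,s\,e^{i\tau\cH}=C(2\tau)s+T^{-1}S(2\tau)p.
\]
So if $U_j(\tau)=e^{i\tau\cH}u_j$ for $j=1,2$, then
\[
\int U_1\overline{U_2}\,e^{i\eta s}\,\mathrm{d}s=\bigl(e^{i(as+bp)}u_1,u_2\bigr)_{L^2(\R)},
\qquad(a,b)=\bigl(\eta C(2\tau),\,\eta S(2\tau)/T\bigr).
\]
The map $(\tau,\eta)\mapsto(a,b)$ is injective for $|\tau|\le\delta$ and $\eta\ne0$, and its Jacobian has absolute value $2|\eta|/T$. By Plancherel's theorem,
\[
\iint_{\R^2}\bigl|\bigl(e^{i(as+bp)}u_1,u_2\bigr)\bigr|^2\,\mathrm{d}a\,\mathrm{d}b=2\pi\|u_1\|_2^2\|u_2\|_2^2.
\]
Hence
\[
\int_{-\delta}^\delta\int_\R|\eta|\,\Bigl|\int U_1\overline{U_2}\,e^{i\eta s}\,\mathrm{d}s\Bigr|^2\mathrm{d}\eta\,\mathrm{d}\tau
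\le\pi T\|u_1\|_2^2\|u_2\|_2^2.
\]
Now insert Duhamel's formula in both factors of $U\overline U$ and apply Minkowski's inequality.
\end{proof}

For $x\in\cX$ we apply the lemma to
\[
U(\tau,s)=\psi(\tau)\psi(s/s_0)\,e^{-2i\kappa T\tau}\varphi(x_{\tau,s}),
\]
and we set $\mathcal E(x)=s_0^{-1}\|\cL U\|_2^2$. We claim that
\begin{equation}\label{energy}
\int_\cX\mathcal E\lesssim1.
\end{equation}

Let $W_s(z)=W(e^sz)$, so that $\varphi_g(x_{\tau,s})=\varphi_{g,W_s}(x\exp\tau Y)$. The operators $-i\partial_\tau$ and $-i\partial_s$ act on this function by applying $\widehat Y$ and $H$ to $W_s$. By \eqref{Yformula}, applying $\cL$ to $e^{-2i\kappa T\tau}\varphi_g(x_{\tau,s})$ replaces $W_s$ by
\[
\Bigl(\kappa\Bigl(\frac{(z-T)^2}z-Ts^2\Bigr)+\frac{c_g-c}z-H\Bigl(\frac1z-\frac1T\Bigr)H\Bigr)W_s.
\]
On the support of $W_s$ we have $\log(z/T)=-s+O(1/\ell)$, where $|s|\le s_0$ and $1/\ell\le s_0$. By \eqref{params}, the norm of this vector is therefore
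\[
\ll\frac{Ts_0}\ell+Ts_0^4+1+\frac{\ell^2s_0}T+\frac\ell T\ll1.
\]
Derivatives falling on the cutoffs also give vectors of bounded norm, because $\ell/(Ts_0)=1$ and $Ts_0^2\ge1$. So \eqref{energy} follows from orthogonality and Lemma~\ref{averages}(i).

By invariance of the measure and Cauchy's inequality,
\begin{equation}\label{localCS}
|P|\le\int_\cX\langle|\varphi_f|^2\rangle(x)^{\frac12}\,I(|\Phi|^2;x)^{\frac12}\,\mathrm{d}x,
\qquad I(\Theta;x)=\frac1{s_0}\iint q(\tau,s)\Theta(x_{\tau,s})\,\mathrm{d}s\,\mathrm{d}\tau.
\end{equation}
We show that each term $\Theta$ of \eqref{decomp} satisfies
\begin{equation}\label{weighted}
|I(\Theta;x)|\le\mathcal E(x)V(x)\quad\text{for some function $V$ with }\|V\|_2\lesssim A.
\end{equation}
For the term $O(A)$ this is the first bound of Lemma~\ref{dispersive}. Now let $\Psi$ be a pair sum of width $\theta$, and put $h=D\theta$.

Suppose that $h\le1/s_0$. The first bound of Lemma~\ref{dispersive}, Sobolev's inequality in $s$, and \eqref{derivs} give
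\[
I(\Psi;x)\ll\mathcal E(x)\int_{-\delta}^\delta\sup_{|s|\le s_0}|\Psi(x_{\tau,s})|\,\mathrm{d}\tau
\ll\mathcal E(x)\,\bigl\langle|\Psi|^2+|\Psi'|^2\bigr\rangle(x)^{\frac12}.
\]
Proposition~\ref{pairs} then yields \eqref{weighted}.

Suppose instead that $h>1/s_0$. Let $q^\flat$ be the convolution of $q$ with $h\psi(hs)$ in the variable $s$. It is supported in $|s|\le2s_0$, so $\|q^\flat\|_2\ll\|\partial_sq^\flat\|_2$. By Plancherel's theorem and the second bound of Lemma~\ref{dispersive},
\[
\|q-q^\flat\|_2+h^{-1}\|\partial_sq^\flat\|_2\ll(T/h)^{\frac12}s_0\,\mathcal E(x).
\]
By \eqref{derivs} and integration by parts,
\[
\iint q\Psi=\iint(q-q^\flat)\Psi+\frac1h\iint\bigl(q^\flat\Psi'''-(\partial_sq^\flat)\Psi''\bigr).
\]
Since $Ts_0=\ell$, Cauchy's inequality gives
\[
I(\Psi;x)\ll\mathcal E(x)\Bigl(\frac\ell h\Bigr)^{\frac12}
\bigl\langle|\Psi|^2+|\Psi''|^2+|\Psi'''|^2\bigr\rangle(x)^{\frac12}.
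\]
Here $J\theta=h/\ell$ and $h>T/\ell$. So, by Proposition~\ref{pairs}, the factor multiplying $\mathcal E(x)$ has squared $L^2$ norm
\[
\lesssim\frac\ell hA^2\Bigl(\frac h\ell+\frac1h\Bigr)\le A^2\Bigl(1+\frac{\ell^3}{T^2}\Bigr)\ll A^2.
\]
This proves \eqref{weighted} in every case.

Finally, \eqref{localCS}, \eqref{weighted}, and H\"older's inequality with exponents $4,2,4$ give
\[
|P|^2\lesssim A\,\bigl\|\langle|\varphi_f|^2\rangle\bigr\|_2\int_\cX\mathcal E\lesssim A\,(T/D)^{\frac12},
\]
by \eqref{energy} and Proposition~\ref{mass}. This is \eqref{goal2}, and Theorem~\ref{mainthm} follows.

\section{Proof of Proposition~\ref{pairs}}\label{s:pairs}
Put $h=D\theta$ and $b=Q^2\theta$, so that $b\lesssim h$. By \eqref{spacing}, $\Psi$ vanishes unless $b\gg1$, and then it has $O(Ab)$ terms at each point. If $h\le T^\varepsilon$, this gives $|\Psi|\lesssim A$, which is enough. So we assume that $h>T^\varepsilon$; in particular $|d|\asymp D$.

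For a smooth function $K$ of compact support on $(\R^2\setminus\{0\})^4$, write
\[
\mathcal I(K)=\int_\cX\sum_{v_1,v_2,v_3,v_4}K(v_1x,v_2x,v_3x,v_4x)\,\mathrm{d}x.
\]
The $v_i$ are primitive, so the number of nonzero terms is bounded uniformly in $x$. Invariance of the measure therefore gives
\begin{equation}\label{parts}
\mathcal I(\partial_XK)=0\quad\text{for }X\in\fg,
\end{equation}
where $\partial_X$ acts on all four vectors at once. This allows us to integrate by parts. In each application the number of terms is $T^{O(1)}$ and the phase is $-d\Sigma$, where
\[
\Sigma=u_1-u_2-u_3+u_4.
\]

Using a smooth partition of unity in $u$, write $\Psi=\sum_j\Psi_j$, where $|u-j\theta|\le\theta$ in $\Psi_j$. There are $O(1/(J\theta))$ values of $j$. Since $b^2/(J\theta)=A^2J\theta$, it suffices to prove that
\begin{equation}\label{onej}
\int_\cX\Psi_j\overline\Psi\lesssim b^2.
\end{equation}
Translating $x$ by $\exp(j\theta Y)$ shifts all the $u_i$ by the same amount and preserves $\Sigma$. We may therefore suppose that $|u_1|\le\theta$. Fix a large absolute constant $k_0$. We split $\overline\Psi$ smoothly into a near part, where $|u_3|\le2k_0\theta$, and far parts, where $|u_3|\asymp k\theta$ for a dyadic $k$ with $k_0\le k\ll1/(J\theta)$.

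\subsection{The far parts}
Use the coordinates
\[
Q^2y_i\ \ (1\le i\le4),\qquad\frac{u_1}\theta,\qquad\frac{u_1-u_2}\theta,\qquad\frac{u_3}{k\theta},\qquad\frac{u_3-u_4}\theta.
\]
In these coordinates the amplitude has bounded derivatives. By \eqref{fields}, so do the coefficients of the vector field $Z=(k\theta)^{-1}\partial_\be$. Moreover
\[
\frac{Z\Sigma}\theta=\frac{S(u_3)^2-S(u_4)^2}{k\theta^2}-\frac{S(u_1)^2-S(u_2)^2}{k\theta^2}.
\]
This function has bounded derivatives. Its absolute value is $\asymp1$, since the first term has that size and the second is $O(1/k)$. Each integration by parts along $Z$ thus gains a factor $h^{-1}$, and the far parts contribute $O(T^{-10})$ to \eqref{onej}.

\subsection{The near part}
Now every $u_i$ is $O(\theta)$. Put $\zeta_i=S(u_i)C(u_i)/\theta$. Then $S(u_i)^2=\theta^2R(\zeta_i)$, where $R$ has bounded derivatives and $R''\asymp1$, provided that $\delta$ is small.

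In the coordinates $(Q^2y_i,\zeta_i)$, the amplitude and the coefficients of $Z_1=\partial_\bh$ and $Z_2=-\theta^{-1}\partial_\be$ have bounded derivatives. For a smooth function $\phi$, write
\[
\Sigma[\phi]=\phi(\zeta_1)-\phi(\zeta_2)-\phi(\zeta_3)+\phi(\zeta_4).
\]
By \eqref{fields}, $Z_1\Sigma=\theta\sigma_1$ and $Z_2\Sigma=\theta\sigma_2$, where $\sigma_1=\zeta_1-\zeta_2-\zeta_3+\zeta_4$ and $\sigma_2=\Sigma[R]$. Put $\sigma=(\sigma_1,\sigma_2)$ and $\omega=(\zeta_1-\zeta_2)(\zeta_1-\zeta_3)$. Since $\zeta_4=\zeta_2+\zeta_3-\zeta_1+\sigma_1$, we have
\[
\Sigma[\phi]=\omega\int_0^1\!\!\int_0^1\phi''\bigl(\zeta_1+r(\zeta_2-\zeta_1)+r'(\zeta_3-\zeta_1)\bigr)\,\mathrm{d}r\,\mathrm{d}r'+O_\phi(|\sigma_1|).
\]
Taking $\phi=R$ shows that $|\omega|\ll|\sigma|$. It follows that $\Sigma[\phi]\ll|\sigma|$ for every $\phi$ with bounded derivatives.

Each $Z_k\zeta_i$ is a function of $\zeta_i$ alone, and it is the same function for all $i$. So every iterated derivative of $\sigma_1$ or $\sigma_2$ along $Z_1$ and $Z_2$ has the form $\Sigma[\phi]$, and is therefore $O(|\sigma|)$.

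Split the amplitude by a smooth cutoff in $hT^{-\varepsilon}\sigma$. By the last remark, this cutoff has bounded derivatives along $Z_1$ and $Z_2$. On the part where $|\sigma|\ge T^\varepsilon/h$, we integrate by parts with the operator
\[
\frac{i(\sigma_1Z_1+\sigma_2Z_2)}{d\theta|\sigma|^2},
\]
which fixes $e^{-id\Sigma}$. Each step gains $(h|\sigma|)^{-1}\le T^{-\varepsilon}$, so this part is negligible.

On the remaining part we have $|\sigma_1|,|\omega|\lesssim1/h\lesssim1/b$, and we count the terms for each $x$. By \eqref{spacing}, the available values of $\zeta$ lie in a bounded interval and are separated by $\gg1/b$. There are $O(b)$ choices of $\zeta_1$. The condition on $\omega$ then leaves $\lesssim b$ choices of $(\zeta_2,\zeta_3)$, and the condition on $\sigma_1$ leaves $\lesssim1$ choices of $\zeta_4$. As $\cX$ has finite volume, \eqref{onej} follows, and so does the proposition.

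\section{Proof of Proposition~\ref{mass}}\label{s:mass}
In this section all vectors belong to the Kirillov model of $f$. Let $\kappa_1=c_f/T^2\in\{\pm1\}$, and define $\xi\in\fg^*$ by
\[
\xi(\be)=T,\qquad\xi(\bh)=0,\qquad\xi(\bff)=\kappa_1T.
\]
The group acts on $\fg^*$ by $(\gamma\eta)(X)=\eta(\Ad(\gamma^{-1})X)$. The point $\xi$ is fixed by the flow of $Y_1=\bff+\kappa_1\be$.

For $\eta\in\fg^*$, $R>0$, and an integer $k\ge0$, set
\[
\|V\|_{\eta,R,k}^2=\sum_{j\le k}\ \sum_{X_1,\dots,X_j\in\{\be,\bh,\bff\}}
\Bigl\|\frac{\widehat X_1-\eta(X_1)}R\cdots\frac{\widehat X_j-\eta(X_j)}R\,V\Bigr\|^2
\]
and
\[
\fm_k(x;\eta,R)=\sup_{V\ne0}\frac{|\varphi_{f,V}(x)|^2}{\|V\|_{\eta,R,k}^2}.
\]
This measures the mass of $f$ at the point $x$ and at frequencies within $R$ of $\eta$. The proof of Lemma~\ref{frostman} shows that it is finite for $k\ge3$. Directly from the definitions,
\begin{equation}\label{equiv}
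\fm_k(x\gamma;\eta,R)\asymp\fm_k(x;\gamma\eta,R)\qquad\text{and}\qquad
\fm_k(x;\eta',R)\asymp\fm_k(x;\eta,R)
\end{equation}
for $\gamma$ in a fixed compact set and $|\eta'-\eta|\ll R$. We abbreviate
\[
\mu(x)=J^{-1}\fm_7(x;\xi,\ell)\qquad\text{and}\qquad\fm(x;R)=\fm_3(x;\xi,R).
\]

\subsection{Preliminary lemmas}
\begin{lemma}\label{segment}
We have $|\varphi_f(x)|^2\ll J\mu(x)$ and
\[
\frac1{s_0}\int_{-2s_0}^{2s_0}|\varphi_f(xa(e^s))|^2\,\mathrm{d}s\ll\mu(x).
\]
\end{lemma}
\begin{proof}
Consider the region $|z-T|\ll\ell$. There, by \eqref{kirillov}, each of $(E-T)/\ell$, $H/\ell$, and $(F-\kappa_1T)/\ell$ is a polynomial in $H/\ell$ with bounded coefficients. These coefficients stay bounded when $H/\ell$ is applied to them repeatedly, since $\ell^2\ge T$. Hence $\|W\|_{\xi,\ell,7}\ll1$, which gives the first bound.

For $\phi\in L^2([-2s_0,2s_0])$, the vector $V=\int\phi(s)W_s\,\mathrm{d}s$ is supported in the same region. Young's inequality gives $\|H^jV\|\ll_j\ell^{j-\frac12}\|\phi\|_2$, so $\|V\|_{\xi,\ell,7}^2\ll\|\phi\|_2^2/\ell$. Thus
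\[
\Bigl|\int\phi(s)\varphi_f(xa(e^s))\,\mathrm{d}s\Bigr|^2=|\varphi_{f,V}(x)|^2\ll\frac J\ell\,\mu(x)\|\phi\|_2^2.
\]
Since $J/\ell=s_0$, the second bound follows by duality.
\end{proof}

\begin{lemma}\label{packing}
Let $R\ge\ell$, and let $\nu$ be a measure on a fixed compact subset of $G$. Suppose that $|\gamma\xi-\xi|\ll R$ on the support of $\nu$, and that $\nu\{\gamma:|\gamma\xi-\eta|\le\ell\}\le\varpi$ for every $\eta\in\fg^*$. Then
\[
\int\mu(x\gamma)\,\mathrm{d}\nu(\gamma)\ll\frac\varpi J\,\fm(x;R).
\]
\end{lemma}
\begin{proof}
By \eqref{equiv}, it is enough to show that
\begin{equation}\label{packsum}
\sum_j\fm_7(x;\eta_j,\ell)\ll\fm(x;R)
\end{equation}
for $\ell$-separated points $\eta_j$ with $|\eta_j-\xi|\ll R$.

Given $i\ne j$, choose $X\in\{\be,\bh,\bff\}$ with $|\eta_i(X)-\eta_j(X)|\gg|\eta_i-\eta_j|$. Expand the fourth power of
\[
\eta_j(X)-\eta_i(X)=(\widehat X-\eta_i(X))-(\widehat X-\eta_j(X))
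\]
and use the symmetry of $\widehat X$. For any smooth vectors $V,V'$, this gives
\[
|(V,V')|\ll\Bigl(1+\frac{|\eta_i-\eta_j|}\ell\Bigr)^{-4}\|V\|_{\eta_i,\ell,4}\|V'\|_{\eta_j,\ell,4}.
\]
If $Z$ is a product of at most three operators $(\widehat X-\xi(X))/R$, then $\|ZV\|_{\eta_j,\ell,4}\ll\|V\|_{\eta_j,\ell,7}$. Since $\fg^*$ has dimension $3$, Schur's test now yields
\[
\Bigl\|\sum_jV_j\Bigr\|_{\xi,R,3}^2\ll\sum_j\|V_j\|_{\eta_j,\ell,7}^2.
\]
Hence $|\sum_j\varphi_{f,V_j}(x)|^2\ll\fm(x;R)\sum_j\|V_j\|_{\eta_j,\ell,7}^2$ for all vectors $V_j$. Optimizing over them gives \eqref{packsum}.
\end{proof}

For $\gamma=n(r)a(e^s)$ we have $(\gamma\xi)(\be)=Te^{-s}$ and $(\gamma\xi)(\bh)=Tre^{-s}$. So Lemma~\ref{packing} applies to the mean over $|r|,|s|\le R/T$, with $\varpi\ll(\ell/R)^2$. We obtain
\begin{equation}\label{borel}
[\mu]_{R/T}(x)\ll\frac T{R^2}\,\fm(x;R)\quad\text{for }\ell\le R\ll T.
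\end{equation}

The arithmetic of $f$ enters through the next lemma.

\begin{lemma}\label{frostman}
For $1\le R\ll T$, we have $\int_\cX\fm(x;R)^2\,\mathrm{d}x\lesssim R^3/T$.
\end{lemma}
\begin{proof}
The space $\cX$ is covered by the points $x=\sigma n(r)a(y)k$, where $\sigma$ lies in a finite subset of $\SL_2(\Z)$, $0\le r\le N$, $y\ge\frac12$, and $k\in\SO(2)$. The measure is a constant times $y^{-2}\,\mathrm{d}r\,\mathrm{d}y\,\mathrm{d}k$. Put $\eta=k\xi$. By \eqref{equiv}, $\fm(x;R)\asymp\fm_3(\sigma n(r)a(y);\eta,R)$. Write $\rho=\rho_\sigma$ and
\[
\chi(z)=\Bigl(1+\frac{(z-\eta(\be))^2}{R^2}\Bigr)^{-1},\qquad\chi_m=\chi\Bigl(\frac{2\pi my}N\Bigr).
\]

If $V=\chi V_1$, then $\|V_1\|+R^{-1}\|(H-\eta(\bh))V_1\|\ll\|V\|_{\eta,R,3}$. Insert the Mellin inversion formula for $V_1$, on each half-line, into the expansion of Lemma~\ref{averages}(ii). Cauchy's inequality then gives
\[
\fm(x;R)\ll\sum_\pm\int_\R\Bigl|\sum_{\pm m>0}\frac{\rho(m)\chi_m\,e^{2\pi imr/N}}{|m|^{\frac12-iv}}\Bigr|^2
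\frac{\mathrm{d}v}{1+(v-\eta(\bh))^2/R^2}.
\]
By the mean value theorem of Montgomery and Vaughan \cite{MoVa}, and by orthogonality in $r$, we have respectively
\[
\sup_r\fm(x;R)\ll\sum_{m\ne0}|\rho(m)|^2\chi_m^2\Bigl(1+\frac R{|m|}\Bigr)
\quad\text{and}\quad
\int_0^N\fm(x;R)\,\mathrm{d}r\ll R\sum_{m\ne0}\frac{|\rho(m)|^2\chi_m^2}{|m|}.
\]
Multiplying these and using $2|\rho(m)\rho(m')|^2\le|\rho(m)|^4+|\rho(m')|^4$, we find that
\[
\int_0^N\fm(x;R)^2\,\mathrm{d}r\ll R\sum_{m\ne0}|\rho(m)|^4\chi_m^2
\sum_{m'\ne0}\chi_{m'}^2\Bigl(\frac1{|m|}+\frac1{|m'|}+\frac R{|mm'|}\Bigr).
\]
Since $y\ge\frac12$, we have $\chi_m\chi_{m'}\ll(1+|m-m'|/R)^{-2}$. The sum of this over $m'$ is $O(R)$. With the extra weight $1/|m'|$, the sum is $O(\min\{1,R/|m|\}\log(T|m|))$. Therefore
\begin{equation}\label{afterr}
\int_0^N\fm(x;R)^2\,\mathrm{d}r\ll R^2\sum_{m\ne0}\frac{|\rho(m)|^4\log(T|m|)}{|m|}\,\chi_m.
\end{equation}

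It remains to integrate over $k$ and $y$. If $\kappa_1=-1$ then $\eta(\be)=T$. If $\kappa_1=1$ then $\eta(\be)=T\cos2\vartheta$, where $\vartheta$ is the angle of $k$. In either case the function $p(z)=\int\chi(z)\,\mathrm{d}k$ satisfies
\[
\int_\R p(z)\,\mathrm{d}z\ll R,\qquad p(z)\ll\frac RT\ \text{ for }|z|\le\frac T2,\qquad
p(z)\ll\frac{R^2}{z^2}\ \text{ for }|z|\ge2T.
\]
Consequently
\[
\int_{1/2}^\infty\!\int\chi_m\,\mathrm{d}k\,\frac{\mathrm{d}y}{y^2}
\ll|m|\int_{|z|\ge\pi|m|/N}\frac{p(z)}{z^2}\,\mathrm{d}z
\ll\frac RT\Bigl(1+\frac{|m|}T\Bigr)^{-2}.
\]
The lemma follows on combining this with \eqref{afterr} and Lemma~\ref{averages}(ii).
\end{proof}

\subsection{Proof of Proposition~\ref{mass}}
Suppose first that $D\le\sqrt T$, so that $J=1$ and $\ell=\sqrt T$. Take $R=T/D$. By Lemma~\ref{segment}, \eqref{borel}, and Lemma~\ref{frostman},
\[
\bigl\|[\,|\varphi_f|^2]_{1/D}\bigr\|_2^2\lesssim\frac{T^2}{R^4}\cdot\frac{R^3}T=D.
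\]

Now let $D\ge\sqrt T$, so that $|d|\asymp D=J\ell$. By Lemma~\ref{segment},
\[
\langle|\varphi_f|^2\rangle(x)\ll\int_{-\delta}^\delta\mu(x\exp\tau Y)\,\mathrm{d}\tau.
\]
We square this and integrate over $\cX$. The flow of $Y_1$ fixes $\xi$, so $\mu(x\exp\sigma Y_1)\asymp\mu(x)$ for $|\sigma|\le\delta$, by \eqref{equiv}. Replacing $x$ by $x\exp\sigma Y_1$ and averaging over $\sigma$, we obtain
\begin{equation}\label{cordoba}
\bigl\|\langle|\varphi_f|^2\rangle\bigr\|_2^2\ll
\int_\cX\mu(x)\int_{-2\delta}^{2\delta}\int_{-\delta}^\delta\mu(x\gamma_{\sigma,\tau})\,\mathrm{d}\sigma\,\mathrm{d}\tau\,\mathrm{d}x,
\end{equation}
where $\gamma_{\sigma,\tau}=\exp(\sigma Y_1)\exp(\tau Y)$.

The parameters $\tau$ and $\sigma$ act as polar coordinates around $\xi$. To see this, describe elements of $\fg^*$ by their values on $(\be,\bh,\bff)$. Then $\xi=(T,0,\kappa T)+(0,0,d)$, and the first summand is fixed by the flow of $Y$. A matrix computation gives
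\[
\gamma_{\sigma,\tau}\xi-\xi=-d\,S(\tau)\,\omega(\sigma,\tau),\qquad
\omega(\sigma,\tau)=\exp(\sigma Y_1)\cdot\bigl(S(\tau),C(\tau),-\kappa S(\tau)\bigr).
\]
The function $\omega$ has bounded derivatives. At the origin, $\omega=(0,1,0)$ and $\partial_\sigma\omega=(2,0,-2\kappa_1)$, and these vectors are linearly independent. Since $\delta$ is small, it follows that
\[
|\gamma_{\sigma,\tau}\xi-\gamma_{\sigma',\tau'}\xi|\gg D\bigl(|\tau-\tau'|+\tau_1|\sigma-\sigma'|\bigr)
\]
whenever $\tau$ and $\tau'$ have the same sign and $|\tau|,|\tau'|\in[\tau_1,2\tau_1]$.

Let $\tau_1\ge1/J$. We apply Lemma~\ref{packing} to the region $\tau_1\le|\tau|\le2\tau_1$, with $R=D\tau_1\ge\ell$ and $\varpi\ll(\ell/D)^2/\tau_1=J^{-2}\tau_1^{-1}$. This region contributes
\[
\ll J^{-3}\tau_1^{-1}\,\fm(x;D\tau_1)
\]
to the inner integrals in \eqref{cordoba}. By \eqref{equiv}, the region $|\tau|\le1/J$ contributes $O(\mu(x)/J)$. This satisfies the same bound with $\tau_1=1/J$, since $\fm_7\le\fm_3$.

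Finally, by \eqref{equiv}, $\fm(x;R)$ changes by a bounded factor under the translations that define $[\,\cdot\,]_{R/T}$. So \eqref{borel} and Lemma~\ref{frostman} give
\[
\int_\cX\mu(x)\,\fm(x;R)\,\mathrm{d}x\ll\int_\cX[\mu]_{R/T}(x)\,\fm(x;R)\,\mathrm{d}x
\ll\frac T{R^2}\int_\cX\fm(x;R)^2\,\mathrm{d}x\lesssim R.
\]
Summing over the $O(\log T)$ dyadic values of $\tau_1$, we conclude that
\[
\bigl\|\langle|\varphi_f|^2\rangle\bigr\|_2^2\lesssim\frac D{J^3}=\frac TD,
\]
because $J^3=\ell^6/T^3=D^2/T$. This completes the proof.

\end{document}
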